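# Deterministic Compressive Arrays: Resolving $k$ Coherent Sources with Almost $k$ Sensors in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** MUSIC locates $k$ sources with a deterministic guarantee, but only when their signals have full rank. For coherent sources, stable recovery from nearly $k$ sensors has required a random array. Explicit arrays, and deterministic sparse Fourier transforms, have required on the order of $k^2$ samples. This paper removes the quadratic barrier. For every grid size $n$ and sparsity $k$, we construct an explicit linear array with
$$m\le k\cdot \exp\big(O(\sqrt{\log k\,\log\log n})\big)\cdot\log^{O(1)}n$$
sensors. It recovers every jointly sparse signal, for any number of snapshots and any rank, with the $\ell_2/\ell_1$ error bound of compressive sensing and with robustness to arbitrary noise. A deterministic decoder attains the $\ell_1/\ell_1$ bound in time almost linear in $k$. For one snapshot, this is a deterministic sparse Fourier transform of arbitrary length $n$ with time and sample complexity $k^{1+\epsilon}\log^{O(1/\epsilon)}n$, for every $0<\epsilon\le1$.

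## I. Introduction

Compressive sensing [2], [3] recovers a $k$-sparse vector of length $n$ from far fewer than $n$ linear measurements. Its original example is Fourier sampling. With high probability, $k\log^{O(1)}n$ random rows of the Fourier matrix have the restricted isometry property (RIP) [4], and $\ell_1$ minimization then recovers all sparse vectors stably. Replacing the random choice by an explicit one is a long-standing problem [7].

The same problem arises in sensor array signal processing. A linear array observing $n$ candidate directions over $r$ snapshots gives the multiple measurement vector (MMV) model
$$Y=AX+N,$$
where $A$ consists of rows of the Fourier matrix and $X\in\mathbb C^{n\times r}$ has $k$ significant rows. The designer chooses only the sensor positions. If $X$ has rank $k$, MUSIC [5] identifies the sources deterministically. It fails for coherent sources, whose rank is smaller.

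Kim, Lee and Ye [1] studied this division between probabilistic compressive sensing and deterministic array processing. Their compressive MUSIC finds $\operatorname{rank}(X)$ sources deterministically, once a compressive sensing step has found the others. Their guarantee for that step uses a random matrix. The basic question therefore remains. Is there an explicit array with about $k$ sensors that stably resolves any $k$ sources, however coherent?

We answer this question up to a subpolynomial factor. Let
$$L=\lceil\log_2n\rceil+2,\qquad Q=L\exp\big(\sqrt{\ln k\,\ln L}\big).$$
Then $Q=k^{o(1)}$ whenever $\log n=k^{o(1)}$. We give an array with $kQ^{O(1)}$ sensors on which mixed norm minimization satisfies
$$\|X-\hat X\|_F\le\frac{3\sigma_k(X)+\eta}{\sqrt k}\qquad\text{for all $X$ and all $N$ with }\|N\|_F\le\eta .$$
Here $\sigma_k(X)$ is the sum of the norms of all but the $k$ largest rows. We also give a deterministic decoder that attains the corresponding $\ell_1$ bound in $rkQ^{O(1)}$ operations. To the best of our knowledge, no explicit Fourier sampling scheme with $k^{2-\Omega(1)}\log^{O(1)}n$ samples was known to give either guarantee.

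The main ingredient is a short explicit list of beamformers, one of which spreads any given set of directions over many beams. A conventional quadratic method is then used only inside each beam, where the problem is small.

Section II fixes the model, and Section III reviews earlier methods. Section IV constructs the beamformers, and Section V states the recovery guarantees. Sections VI and VII contain the discussion and conclusions. The longer proofs are in the appendices.

## II. Problem Formulation and Mathematical Preliminaries

Write $e(u)=\exp(2\pi iu)$, and let $|u|_{\mathbb T}$ be the distance from $u$ to the nearest integer. The rows of $X$ are $\mathbf x^0,\dots,\mathbf x^{n-1}$, and $X^I$ is obtained by setting the rows outside $I$ to zero. We use the mixed norms
$$\|X\|_{2,p}=\Big(\sum_j\|\mathbf x^j\|^p\Big)^{1/p},\qquad p\in\{1,2\},$$
so that $\|X\|_{2,2}=\|X\|_F$. The wavefield of $X$ is
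$$f_X(t)=\sum_{j=0}^{n-1}\mathbf x^j e(jt/n),\qquad t\in\mathbb Z_n .$$

**Definition 2.1 (Array MMV problem).** An array is a list $\Omega=(t_1,\dots,t_m)$ of positions in $\mathbb Z_n$. Its steering matrix is $A=[e(t_aj/n)]_{a,j}$. The problem is to estimate $X$ from $Y=AX+N$.

The entries of $A$ have modulus one, and nothing is assumed about $X$ or $N$. A position may be listed more than once. It needs only one physical sensor, whose reading and noise are then counted once per occurrence.

As usual for sparse Fourier transforms, we count arithmetic operations, comparisons, roundings and evaluations of elementary functions at unit cost. Integers have $O(\log n)$ bits. Sparse matrices are stored as lists of their nonzero rows.

**Definition 2.2 (Scale parameters).** For $2\le k\le n$, let $W=\lceil Q\rceil$, and let $D$ be the least integer with $W^D\ge k$.

Since $D-1\le\sqrt{\ln k/\ln L}$, we have
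$$L^D\le Q,\qquad k\le W^D\le kW,\qquad D\le L,\qquad W\ge4,\qquad \log Q=O(L).\tag{II.1}$$
All implied constants are absolute. In particular, $L^{O(D)}=Q^{O(1)}$.

**Definition 2.3 (Fejér beam pattern).** For a positive integer $M$, let $\alpha_M(c)=(M-|c|)/M^2$ for $|c|<M$, and put
$$F_M(u)=\sum_{|c|<M}\alpha_M(c)e(cu)=\Big(\frac{\sin\pi Mu}{M\sin\pi u}\Big)^2 .$$

We use the elementary facts
$$\sum_{\beta\in\mathbb Z_M}F_M(u-\beta/M)=1,\qquad F_M(u)\le\frac1{(2M|u|_{\mathbb T})^2},\qquad F_M(u)\ge\frac13\ \text{ if }|u|_{\mathbb T}\le\frac1{2M}.\tag{II.2}$$
The weights $\alpha_M(c)$ sum to $1/M$ on each residue class modulo $M$.

## III. Conventional Arrays and Algorithms

This section reviews the available approaches and their limitations for coherent sources.

### A. MUSIC and Compressive MUSIC [1], [5]

When $X$ has rank $k$, the range of $AX$ is the span of the active steering vectors, and $k+1$ sensors suffice without noise. The benefit decreases with the rank [6]. At rank one, compressive MUSIC must find $k-1$ sources by an ordinary single-snapshot method.

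### B. Uniform and Nested Arrays [13], [14]

Prony's method and spatial smoothing identify $k$ coherent sources from $2k$ consecutive sensors. This is unstable on a fine grid. The vector with entries $(-1)^j\binom{2k-1}{j}$ has wavefield $(1-e(t/n))^{2k-1}$, of modulus at most $(4\pi k/n)^{2k-1}$ on those sensors. Nested arrays gain aperture through the covariance matrix, but assume uncorrelated sources.

### C. Random Arrays [4], [15], [16]

Random sampling attains $k\log^{O(1)}n$ samples, and randomized sparse Fourier transforms attain a similar running time. The guarantees are probabilistic, and no efficient test is known that certifies a sampled array in this range.

### D. Incoherent Arrays and Deterministic Sparse Fourier Transforms [8]–[11]

The algorithms of Iwen, of Merhi, Zhang, Iwen and Christlieb, and of Li and Nakos use $k^2\log^{O(1)}n$ samples and operations. Akavia's algorithm is also polynomial in $k$ and $\log n$. These methods control interference one pair of frequencies at a time. For $n\ge2m$, the Welch bound forces the mutual coherence to be at least of order $m^{-1/2}$. Arguments based on coherence alone therefore need $m$ of order $k^2$.

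### E. Explicit Matrices of Other Types [12], [17]–[20]

More is known when the matrix can be designed freely. Expander graphs give explicit matrices for $\ell_1$ recovery [17], [18]. Bourgain et al. [19] obtained explicit RIP matrices of order slightly above $m^{1/2}$. Kümmerle and Mixon [20] recently reached order $m^{2/3-o(1)}$ with $m/n\to0$. These results do not provide sensor positions for a linear array.

The closest result is due to Cheraghchi and Indyk [12]. They gave a deterministic sparse Walsh–Hadamard transform with an $\ell_1/\ell_1$ guarantee and running time $k^{1+\epsilon}\log^{O(1)}n$. Their method uses linear condensers, and hence the many subgroups of a binary vector space. The group $\mathbb Z_n$ may have no nontrivial proper subgroup.

### F. Main Contributions of Deterministic Compressive Arrays

The central new step is Theorem 4.2, which builds a disperser out of beam patterns on $\mathbb Z_n$. Only a small fraction of the beamformers may work for a given signal, so their estimates cannot be combined by a median. We combine them by a greedy matching.

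Several ideas come from earlier work:

- Sorting frequencies into beams by dilation and windowing is standard [15], [16].
- Trying different divisions of a bit string into blocks comes from the dispersers of Saks, Srinivasan and Zhou [21]. Using one hash function for all blocks comes from the theory of block sources [22]. Passing to a regular subtree is familiar from Bourgain's work [23].
- Incoherent measurements inside buckets appear in [18], and a hierarchy of bucket sizes for $\ell_2/\ell_1$ recovery appears in [25].
- Lemma 4.3 is a version of the known quadratic algorithms [8], [11]. It uses inverses of primes as in [24].

## IV. Beam Separation Criterion for Deterministic Arrays

Let $\mathcal P$ be the set of the first $10DWL$ primes, and let $P$ be the least power of two exceeding them all. Chebyshev's estimate and (II.1) give $P\le WL^{O(1)}$. Hence
$$(2P)^d\le W^dQ^{O(1)},\qquad 0\le d\le D.\tag{IV.1}$$

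**Definition 4.1 (Multiscale beamformer).** A beamformer $h$ of depth $d\in\{1,\dots,D\}$ is specified by a prime $q\in\mathcal P$ and integers $0\le b_1<\dots<b_d<L$. Its sensor spacings are
$$\omega_i=\Big\lfloor\frac{n}{2^{b_i}q}\Big\rfloor,\qquad i=1,\dots,d .$$
Its beams are indexed by $\beta\in\mathbb Z_P^d$. The gain of beam $\beta$ in direction $j$ is
$$w_{h,\beta}(j)=\prod_{i=1}^dF_P\Big(\frac{\omega_ij}{n}-\frac{\beta_i}{P}\Big).$$
We write $h(j)$ for the beam with $|\omega_ij/n-\beta_i/P|_{\mathbb T}\le1/(2P)$ for all $i$, breaking ties by a fixed rule. The family of these beamformers is $\mathcal H_d$. The family $\mathcal H_0$ has one member, with a single beam of gain one.

We have $|\mathcal H_d|\le|\mathcal P|L^d=Q^{O(1)}$. By (II.2),
$$\sum_\beta w_{h,\beta}(j)=1,\qquad w_{h,h(j)}(j)\ge3^{-d}.\tag{IV.2}$$
A beamformer divides both the signal and the noise among its beams.

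**Lemma 4.1.** *Let $h\in\mathcal H_d$ and let $\Theta$ be an array. Suppose that we observe*
$$y(t,c)=f_V(t+c\cdot\omega)+\nu(t,c),\qquad t\in\Theta,\quad c\in\{1-P,\dots,P-1\}^d .$$
*Put $\alpha_c=\prod_i\alpha_P(c_i)$ and $y_\beta(t)=\sum_c\alpha_c\,e(-c\cdot\beta/P)\,y(t,c)$. Then $y_\beta=f_{V_\beta}+\nu_\beta$ on $\Theta$, where $V_\beta$ has rows $w_{h,\beta}(j)\mathbf v^j$, and*
$$\sum_\beta\big(\|V_\beta\|_{2,1}+\|\nu_\beta\|_F\big)\le\|V\|_{2,1}+\|\nu\|_F .$$

*Proof.* The formula for $V_\beta$ follows from Definition 2.3, and (IV.2) gives $\sum_\beta\|V_\beta\|_{2,1}=\|V\|_{2,1}$. The weights $\alpha_c$ sum to $P^{-d}$ on each residue class. Parseval's identity and the Cauchy–Schwarz inequality therefore give
$$\sum_\beta\|\nu_\beta(t)\|^2=P^d\sum_{\bar c\in\mathbb Z_P^d}\Big\|\sum_{c\equiv\bar c}\alpha_c\nu(t,c)\Big\|^2\le\sum_c\alpha_c\|\nu(t,c)\|^2\le P^{-d}\sum_c\|\nu(t,c)\|^2 .$$
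Summing over $t$ and applying Cauchy–Schwarz to the $P^d$ beams yields $\sum_\beta\|\nu_\beta\|_F\le\|\nu\|_F$. ∎

Define
$$s_0=1,\qquad s_d=P(6WL^2)^d\quad(1\le d\le D).$$
Thus $s_d\le W^dQ^{O(1)}$.

**Theorem 4.2 (Beam separation criterion).** *Let $0\le d\le D$. For every $S\subset\{0,\dots,n-1\}$ with $|S|\ge s_d$, some $h\in\mathcal H_d$ satisfies $|h(S)|\ge W^d/2$.*

*Proof.* See Appendix A. ∎

The threshold $s_d$, the number of beams, and the guaranteed number of occupied beams agree up to $Q^{O(1)}$. Moreover, only $Q^{O(1)}$ beamformers are used. An argument based on pairwise collisions would use about $|S|$ beamformers, which is the source of the quadratic cost.

The next lemma supplies the estimator used inside each beam.

**Lemma 4.3.** *Let $R\ge1$ be an integer with $\log R=O(L)$. There is an explicit array $\Theta_R$ with at most $R^2L^{O(1)}$ sensors and the following property. Given $y=f_U+\nu$ on $\Theta_R$, a deterministic procedure uses $rR^2L^{O(1)}$ operations and returns $Z$, with at most $RL^{O(1)}$ nonzero rows, such that*
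$$\max_j\|\mathbf z^j-\mathbf u^j\|\le\frac{\|U\|_{2,1}+\|\nu\|_F}{R}.$$
*If $y=0$, then $Z=0$.*

*Proof.* See Appendix B. ∎

Let $\Omega_{d,R}$ be the list of all positions $t+c\cdot\omega$, where $h\in\mathcal H_d$, $t\in\Theta_R$ and $c\in\{1-P,\dots,P-1\}^d$. Its data are processed as follows.

**(Algorithm 1: Estimation at one scale)**

1. For each $h\in\mathcal H_d$, compute the beam outputs $y_\beta(t)$ by $d$-dimensional FFTs.
2. Apply Lemma 4.3 to each beam $(h,\beta)$, obtaining $Z_{h,\beta}$. Put $E_h(j)=\mathbf z_{h,h(j)}^j/w_{h,h(j)}(j)$. Call $j$ a candidate if some $E_h(j)$ is nonzero.
3. Form a multigraph whose vertices are the beams. For each candidate $j$ and each pair $h\ne h'$, join $(h,h(j))$ to $(h',h'(j))$ by an edge of weight $\|E_h(j)-E_{h'}(j)\|$.
4. Scan the edges in order of nonincreasing weight, accepting an edge if both ends are still unmatched. Let $u(h,\beta)$ be the weight of the accepted edge at $(h,\beta)$, or zero if there is none.
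5. For each candidate $j$, choose $h$ minimizing $u(h,h(j))$ and set $\mathbf z^j=E_h(j)$. Set all other rows to zero.

If two beams disagree, at least one of them is inaccurate. Step 4 charges the disagreement to both, and charges no beam twice.

**Theorem 4.4.** *Let $R$ be as in Lemma 4.3. Suppose that Algorithm 1 receives the wavefield of $V$ on $\Omega_{d,R}$, with noise $N$. Then fewer than $s_d$ indices $j$ violate*
$$\|\mathbf z^j-\mathbf v^j\|\le\frac{6\cdot3^d|\mathcal H_d|}{RW^d}\big(\|V\|_{2,1}+\|N\|_F\big).\tag{IV.3}$$
*The array has at most $W^dR^2Q^{O(1)}$ sensors, and the algorithm uses $rW^dR^2Q^{O(1)}$ operations.*

*Proof.* See Appendix C. ∎

## V. Sufficient Conditions for Sparse Recovery Using Deterministic Arrays

### A. The Array

Small depths give coarse estimates with few exceptions. Large depths give fine estimates with more exceptions. We use all depths together. Put
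$$\Gamma=6\cdot3^D\max_d|\mathcal H_d|,\qquad G=4+75\sum_{d=1}^D\frac{s_d}{W^{d-1}} .$$
Both are $Q^{O(1)}$. For $p\in\{1,2\}$, let
$$R_{d,p}=\big\lceil16\,\Gamma G\,W^{(D-d)(1-1/p)}\big\rceil .$$

**Definition 5.1.** The deterministic compressive array $\Omega(n,k)$ is the concatenation of the arrays $\Omega_{d,R_{d,p}}$ for $0\le d\le D$ and $p\in\{1,2\}$.

Since $W^dR_{d,p}^2\le kQ^{O(1)}$, Theorem 4.4 gives
$$m\le kQ^{O(1)}.\tag{V.1}$$
Listing the positions takes $kQ^{O(1)}$ operations. It requires only a prime sieve, integer divisions and modular inverses. From now on, $A$ is the steering matrix of this array.

### B. Guarantee for One Pass

**(Algorithm 2: Combination of scales)**

1. For $d=0,\dots,D$, run Algorithm 1 on $\Omega_{d,R_{d,p}}$, obtaining $Z_d$.
2. For $d\ge1$, form $\Delta_d$ by setting the $2s_d$ largest rows of $Z_d-Z_{d-1}$ to zero.
3. Return $Z=Z_0+\Delta_1+\dots+\Delta_D$.

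**Theorem 5.1.** *Let $p\in\{1,2\}$. On input $AV+N$, Algorithm 2 uses $rkQ^{O(1)}$ operations. For every index set $I$ with $|I|\le4k$,*
$$\|(Z-V)^I\|_{2,p}\le\tfrac1{16}\,k^{1/p-1}\big(\|V\|_{2,1}+\|N\|_F\big).\tag{V.2}$$

*Proof.* See Appendix C. ∎

### C. Guarantee for Fast Recovery

To replace the full signal norm by its tail, we iterate on the residual and prune, as in CoSaMP [26].

**(Algorithm 3: Iterative recovery)**

1. Set $X_0=0$.
2. For $i=0,\dots,11L-1$, evaluate $Y-AX_i$ by Lemma D.1 and apply Algorithm 2 to it, obtaining $Z$. Let $X_{i+1}$ retain the $2k$ largest rows of $X_i+Z$.
3. Return $\hat X=X_{11L}$.

**Theorem 5.2 (Main theorem).** *Let $2\le k\le n$ and $p\in\{1,2\}$. The explicit array $\Omega(n,k)$ has at most $kQ^{O(1)}$ sensors. For every $r\ge1$, every $X\in\mathbb C^{n\times r}$ and every $N$, Algorithm 3 on input $Y=AX+N$ returns a matrix with at most $2k$ nonzero rows such that*
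$$\|X-\hat X\|_{2,p}\le6\,k^{1/p-1}\big(\sigma_k(X)+\|N\|_F\big)+n^{-10}\|X\|_{2,p}.\tag{V.3}$$
*It uses $rkQ^{O(1)}$ operations for $p=1$, and $rk^{3/2}Q^{O(1)}$ operations for $p=2$.*

*Proof.* See Appendix D. ∎

- For every $0<\epsilon\le1$, we have $Q^{O(1)}\le k^\epsilon L^{O(1/\epsilon)}$. The case $r=p=1$ is the sparse Fourier transform stated in the abstract.
- Every array needs at least $k$ sensors, and every decoder must write $k$ rows. For $\log n=k^{o(1)}$, the sensor count and the running time for $p=1$ are therefore optimal up to $k^{o(1)}$.
- If each reading has error at most $\varsigma$, the noise term for $p=2$ is at most $Q^{O(1)}\varsigma$. An error of order $\varsigma$ is unavoidable, because the noise can imitate a source of that amplitude.
- The last term in (V.3) comes from the finite number of iterations and the approximate evaluation of the residual. The exponent $10$ can be replaced by any constant.

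### D. Guarantee for the Mixed Norm Approach

The array also works with the standard convex decoder, for which that last term is absent.

**Corollary 5.3.** *Suppose that $\|N\|_F\le\eta$, and let $\hat X$ minimize $\|Z\|_{2,1}$ subject to $\|AZ-Y\|_F\le\eta$. Then*
$$\|X-\hat X\|_F\le\frac{3\sigma_k(X)+\eta}{\sqrt k}.$$
*In particular, every $X$ with at most $k$ nonzero rows is recovered exactly when $\eta=0$. Moreover, $\|A\mathbf v\|\ge14\sqrt k\,\|\mathbf v\|$ for every $4k$-sparse vector $\mathbf v$.*

*Proof.* See Appendix D. ∎

In the notation of [1], the left RIP constant of $A/\sqrt m$ thus satisfies $1-\delta^L_{4k}\ge Q^{-O(1)}$.

## VI. Discussion

### A. Comparison with the Walsh–Hadamard Case [12]

For $r=p=1$, Theorem 5.2 gives for every cyclic group the form of complexity that Cheraghchi and Indyk obtained for binary vector spaces. The same samples also give the $\ell_2/\ell_1$ guarantee. Because $n$ is arbitrary, the Chinese remainder theorem extends the results to planar and volumetric grids with pairwise coprime side lengths.

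### B. Comparison with Explicit Restricted Isometries [19], [20]

We do not prove a two-sided RIP. Inequality (V.2) yields a robust null space property directly, and this is enough for stable recovery. Compared with a random array, the loss is a factor $Q^{O(1)}$ in the sensor count and in the noise amplification.

### C. Discretization

Physical directions need not lie on a grid. A Gaussian taper, as used in nonuniform FFTs [28], reduces this case to the previous one. Represent the sensor positions by integers in $(-n/2,n/2]$. Let $\ell=aL$ for a sufficiently large absolute integer constant $a$, and put $g(t)=\exp(-\pi\ell t^2/n^2)$.

**Corollary 6.1.** *Suppose that $k'=(2\ell+1)k\le n$. Let $f(t)=\sum_{i=1}^k\mathbf c_i\,e(\theta_it)$, with arbitrary real $\theta_i$ and $\mathbf c_i\in\mathbb C^r$. From samples of $f$ on $\Omega(n,k')$ with noise $N$, one can deterministically compute $\hat X$ such that*
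$$\Big(\frac1n\sum_{-n/2<t\le n/2}\|f_{\hat X}(t)-g(t)f(t)\|^2\Big)^{1/2}\le\frac{6\|N\|_F}{\sqrt k}+4n^{-10}\sum_i\|\mathbf c_i\| .$$

*Proof.* See Appendix E. ∎

No separation between the directions is required. Since $g(t)\ge e^{-\pi}$ for $|t|\le n/\sqrt\ell$, the sparse array stably reproduces a fully populated array of aperture $\Theta(n/\sqrt{\log n})$. Spatially smoothed MUSIC can then be applied to this virtual array.

## VII. Conclusions and Future Works

Randomness is not needed to resolve coherent sources with an almost linear number of sensors. An explicit union of generalized arithmetic progressions suffices, and it admits a deterministic decoder with almost linear running time.

The result is asymptotic. Its constants are large, and we make no claim of an advantage at practical array sizes. Three questions remain open: whether $Q^{O(1)}$ can be reduced to $\log^{O(1)}n$, whether the bound for $p=2$ can be attained in almost linear time, and whether an explicit array of this size can satisfy the two-sided RIP.

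## Appendix A: Proof of Theorem 4.2

A *cell* of level $b$ is an interval $[z2^b,(z+1)2^b)$, and $z$ is its *index*. We use levels $0,\dots,L-2$. The root cell $[0,2^{L-2})$ contains all directions.

Call a set $T$ a *tree of depth $d$*, with levels $0=b_1<\dots<b_{d+1}$, if the following hold:

- $T$ lies in one cell of level $b_{d+1}$.
- For each $i\le d$, every cell of level $b_{i+1}$ meeting $T$ contains exactly $W$ cells of level $b_i$ meeting $T$. The indices of these $W$ cells are congruent modulo $3$.

Such a tree has $W^d$ points. A tree of depth zero is a single point.

**Lemma A.1.** *Every set $S$ of at least $(6WL^2)^d$ directions contains a tree of depth $d$.*

*Proof.* We prove the following for $i=1,\dots,d+1$. There are levels $b_1<\dots<b_i$ and at least $(6WL^2)^{d+1-i}$ cells of level $b_i$, each containing a tree in $S$ of depth $i-1$ with these levels. For $i=1$, take the points of $S$.

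Suppose the claim holds for some $i\le d$. Keep the cells whose indices lie in the most popular residue class modulo $3$, and call them atoms. Their number $a$ satisfies $a\ge(6WL^2)^{d+1-i}/3\ge W$.

Call a cell *heavy* if it contains at least $W$ atoms. The root is heavy, and no atom is heavy. Let $\mu$ be the number of minimal heavy cells. Every heavy cell contains a minimal one, so there are at most $\mu L$ heavy cells.

Assign each atom to the smallest heavy cell containing it. The atom lies in a half of that cell that is not heavy. Hence each heavy cell receives fewer than $2W$ atoms, and $a\le2W\mu L$.

Some level $b_{i+1}>b_i$ therefore has at least
$$\frac{\mu}{L}\ge\frac{a}{2WL^2}\ge(6WL^2)^{d-i}$$
heavy cells. In each of them, take the union of the trees in exactly $W$ atoms. This proves the claim for $i+1$. ∎

*Proof of Theorem 4.2.* The case $d=0$ is immediate, so let $d\ge1$. Divide $[0,n)$ into $P$ half-open intervals of equal length. One of them contains at least $(6WL^2)^d$ points of $S$. By Lemma A.1, there is a tree $T\subset S$ of depth $d$ with
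$$|j-j'|<n/P\qquad(j,j'\in T).\tag{A.1}$$
For $q\in\mathcal P$, let $h_q$ be the beamformer specified by $q$ and the levels $b_1,\dots,b_d$ of $T$.

Take distinct $j,j'\in T$, and let $i$ be the largest index for which their cells of level $b_i$ differ. These cells lie in the same cell of level $b_{i+1}$. Hence
$$z=\lfloor j/2^{b_i}\rfloor-\lfloor j'/2^{b_i}\rfloor$$
is a nonzero multiple of $3$. By the definition of $\omega_i$, (A.1) and $q<P$,
$$\Big|\frac{q\,\omega_i(j-j')}{n}-z\Big|\le\Big|\frac{j-j'}{2^{b_i}}-z\Big|+\frac{q|j-j'|}{n}<2.\tag{A.2}$$

If $h_q(j)=h_q(j')$, then $|\omega_i(j-j')/n|_{\mathbb T}\le1/P$. Thus $q\omega_i(j-j')/n$ is at distance less than $1$ from a multiple of $q$. By (A.2), $q$ divides one of
$$z-2,\quad z-1,\quad z,\quad z+1,\quad z+2 .$$
These integers are nonzero and have absolute value below $2^L$. Each has fewer than $L$ prime divisors.

For fixed $j$, the pair $(i,z)$ takes at most $dW$ values as $j'$ ranges over all of $T$. Consequently, $j$ shares its beam with another point of $T$ for at most $5dWL\le|\mathcal P|/2$ primes. Averaging over $q$, we find a prime for which at least half the points of $T$ share their beam with no other point of $T$. For that prime, $|h_q(S)|\ge W^d/2$. ∎

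## Appendix B: Proof of Lemma 4.3

*The array.* Let $M$ be the least power of two for which the number $J$ of primes $q<M$ not dividing $n$ satisfies
$$J\ge1200R\log_2(nM).\tag{B.1}$$
Chebyshev's estimate gives $M=O(R\log^2(nR))$. Also $M\ge J\ge1200RL$. In this appendix, $q$ ranges over these $J$ primes, and $\bar q$ is the inverse of $q$ modulo $n$.

Let $\Theta_R$ list the positions $c\bar q+\tau$, where $|c|<M$ and $\tau\in\{0,1,2,4,\dots,2^{L-2}\}$. It has fewer than $2JML$ entries. By FFTs, compute
$$B_{q,\gamma}(\tau)=\sum_{|c|<M}\alpha_M(c)\,e(-c\gamma/M)\,y(c\bar q+\tau),\qquad\gamma\in\mathbb Z_M .$$
The signal part of this quantity is $\sum_lF_M(\bar ql/n-\gamma/M)\,\mathbf u^le(l\tau/n)$.

*Interference.* Fix $j$. Choose $\gamma_q$ with $|\bar qj/n-\gamma_q/M|_{\mathbb T}\le1/(2M)$, and put $g_q=F_M(\bar qj/n-\gamma_q/M)\ge1/3$. We claim that, for $l\ne j$,
$$\sum_qF_M(\bar ql/n-\gamma_q/M)\le4\log_2(nM).\tag{B.2}$$

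Choose representatives $\Delta\equiv l-j$ and $a_q\equiv\bar q\Delta$ modulo $n$, both of absolute value at most $n/2$. Then $qa_q=\Delta+\kappa_qn$ for an integer $\kappa_q$. This number is nonzero and has absolute value below $nM$. Hence at most $\log_2(nM)$ primes share any given value of $\kappa_q$.

Furthermore, $|a_q|/n\ge(|\kappa_q|-1/2)/M$, so
$$|\bar ql/n-\gamma_q/M|_{\mathbb T}\ge(|\kappa_q|-1)/M .$$
By (II.2), the summand in (B.2) is at most $1/(4(|\kappa_q|-1)^2)$ when $|\kappa_q|\ge2$. It is at most $1$ otherwise. Since $3+\pi^2/12<4$, the claim follows.

Put $\rho=\|U\|_{2,1}+\|\nu\|_F$. For every $\tau$,
$$\big\|B_{q,\gamma_q}(\tau)/g_q-\mathbf u^je(j\tau/n)\big\|\le\xi_q,\tag{B.3}$$
where
$$\xi_q=3\sum_{l\ne j}F_M(\bar ql/n-\gamma_q/M)\|\mathbf u^l\|+\frac3M\sum_{c,\tau}\|\nu(c\bar q+\tau)\| .$$
By (B.1), (B.2) and Cauchy–Schwarz,
$$\frac1J\sum_q\xi_q\le\frac{12\log_2(nM)}{J}\|U\|_{2,1}+3\sqrt{\frac{2L}{JM}}\,\|\nu\|_F\le\frac{\rho}{100R}.\tag{B.4}$$

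*Location.* Each pair $(q,\gamma)$ reports one direction, as follows.

1. For $0\le i\le L-2$, let $\phi_i\in\mathbb R/\mathbb Z$ be the argument of the scalar $B_{q,\gamma}(2^i)B_{q,\gamma}(0)^*$, divided by $2\pi$. The argument of zero is taken to be zero.
2. Set $\psi_{L-2}=\phi_{L-2}$. For decreasing $i$, let $\psi_i$ be the solution of $2\psi_i\equiv\psi_{i+1}$ that is closer to $\phi_i$.
3. Report the integer nearest to $n\psi_0$, modulo $n$.

Suppose that $\|\mathbf u^j\|>\rho/R$. By (B.4), at least half the primes satisfy $\xi_q\le\|\mathbf u^j\|/50$. For such a prime, (B.3) gives
$$B_{q,\gamma_q}(2^i)B_{q,\gamma_q}(0)^*=g_q^2\|\mathbf u^j\|^2\big(e(2^ij/n)+\zeta_i\big),\qquad|\zeta_i|<1/20 .$$
Hence $|\phi_i-2^ij/n|_{\mathbb T}\le1/8$.

If $\psi_{i+1}$ is within $1/8$ of $2^{i+1}j/n$, then one of its two halves has half that error. This half is within $3/16<1/4$ of $\phi_i$, so it is selected. The error therefore halves at every step, and $|\psi_0-j/n|_{\mathbb T}\le1/(8n)$. Thus $j$ is reported at least $J/2$ times.

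*Estimation.* Keep the directions reported at least $J/2$ times. There are at most $2M$ of them. For each kept $j$, set
$$\mathbf z^j=\frac1J\sum_qB_{q,\gamma_q}(0)/g_q ,$$
and set the other rows to zero. A kept row has error at most $\rho/(100R)$ by (B.3) and (B.4). Every other row has error $\|\mathbf u^j\|\le\rho/R$.

The total cost is $rJML^{O(1)}$, and zero data give zero estimates. ∎

## Appendix C: Proof of Theorems 4.4 and 5.1

In both proofs, $\rho=\|V\|_{2,1}+\|N\|_F$.

*Proof of Theorem 4.4.* For each beamformer $h$, use the notation of Lemma 4.1 and define
$$u^*(h,\beta)=\frac{3^d}{R}\big(\|V_\beta\|_{2,1}+\|\nu_\beta\|_F\big).$$
Lemma 4.3, (IV.2) and Lemma 4.1 give
$$\|E_h(j)-\mathbf v^j\|\le u^*(h,h(j))\quad\text{for all }h,j,\qquad\sum_{h,\beta}u^*(h,\beta)\le\frac{3^d|\mathcal H_d|\rho}{R}.\tag{C.1}$$

By the triangle inequality, the weight of an edge is at most the sum of $u^*$ over its two ends. The accepted edges have disjoint ends, so $\sum u\le2\sum u^*$. Hence
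$$\sum_{h,\beta}(u+u^*)(h,\beta)\le\frac{3\cdot3^d|\mathcal H_d|\rho}{R}.\tag{C.2}$$

Every edge is either accepted or meets an accepted edge of at least the same weight. Its weight is therefore at most the larger value of $u$ at its ends. Step 5 selects the beam of $j$ with the smallest $u$, so $\|\mathbf z^j-E_h(j)\|\le u(h,h(j))$ for every $h$. This also holds when $j$ is not a candidate, since both vectors then vanish. With (C.1), we obtain
$$\|\mathbf z^j-\mathbf v^j\|\le(u+u^*)(h,h(j))\qquad\text{for all }h,j.\tag{C.3}$$

Let $\lambda$ be the right side of (IV.3), and suppose that at least $s_d$ indices have error greater than $\lambda$. By Theorem 4.2, they occupy at least $W^d/2$ beams of some beamformer. By (C.3), $u+u^*>\lambda$ on each of these beams. The left side of (C.2) then exceeds $\lambda W^d/2$, which equals its right side. This is a contradiction.

The array has $|\mathcal H_d|(2P-1)^d|\Theta_R|\le W^dR^2Q^{O(1)}$ entries, by (IV.1). Steps 1 and 2 cost $rW^dR^2Q^{O(1)}$ operations. There are at most $|\mathcal H_d|P^dRL^{O(1)}$ candidates, and each creates at most $|\mathcal H_d|^2$ edges. The remaining steps therefore obey the same bound. ∎

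*Proof of Theorem 5.1.* We have $R_{d,p}W^d\ge16\,\Gamma G\,k^{1-1/p}W^{d/p}$. Put
$$\Lambda=\frac{k^{1/p-1}\rho}{16G},\qquad\lambda_d=\Lambda W^{-d/p}.$$
By Theorem 4.4, the rows of $Z_d-V$ have norm at most $\lambda_d$ outside a set $\mathcal E_d$ with $|\mathcal E_d|<s_d$. In particular, $\mathcal E_0$ is empty. Since $W\ge4$, we also have $\lambda_d\le\lambda_{d-1}/2$.

Fewer than $2s_d$ rows of $Z_d-Z_{d-1}$ have norm greater than $2\lambda_{d-1}$. Hence every row of $\Delta_d$ has norm at most $2\lambda_{d-1}$. Let $\mathcal F_d$ be the union of $\mathcal E_d$ and the set of rows deleted in forming $\Delta_d$. Then $|\mathcal F_d|\le3s_d$.

If $j$ lies in no $\mathcal F_d$, the sum defining $\mathbf z^j$ telescopes, and its error is at most $\lambda_D$. Otherwise, let $d\ge1$ be the first index with $j\in\mathcal F_d$. In row $j$, the sum through $\Delta_{d-1}$ equals $Z_{d-1}$, which has error at most $\lambda_{d-1}$. The remaining terms contribute at most $2\sum_{i\ge d-1}\lambda_i\le4\lambda_{d-1}$.

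It follows that, for $|I|\le4k$,
$$\|(Z-V)^I\|_{2,p}^p\le4k\lambda_D^p+\sum_{d=1}^D3s_d(5\lambda_{d-1})^p\le G\Lambda^p .$$
Since $G\ge1$, this proves (V.2). The operation count follows from Theorem 4.4. ∎

## Appendix D: Proof of Theorem 5.2 and Corollary 5.3

The residual is evaluated by the Taylor expansion method for nonuniform FFTs [27].

**Lemma D.1.** *Let $U$ have at most $2k$ nonzero rows, and fix $p\in\{1,2\}$. The rows of $AU$ used by Algorithm 2 can be computed with Frobenius error at most $n^{-10}\|U\|_{2,p}$ in $rk^{2-1/p}Q^{O(1)}$ operations.*

*Proof.* The array $\Omega_{d,R}$ is a union of at most $RQ^{O(1)}$ progressions of the form
$$\tau+\sum_{i=0}^dc_i\omega_i,\qquad|c_i|<M_i .$$
Here $\omega_0=\bar q$ and $M_0=M$ come from Appendix B, and $M_i=P$ for $i\ge1$.

Write $\omega_ij/n\equiv(\beta_i(j)+\vartheta_i(j))/M_i$ modulo $1$, with $\beta_i(j)$ an integer and $|\vartheta_i(j)|\le1/2$. On the progression, the wavefield equals
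$$\sum_j\mathbf u^je(j\tau/n)\prod_{i=0}^de\big(c_i\beta_i(j)/M_i\big)\,e\big(c_i\vartheta_i(j)/M_i\big).$$
Replace each last factor by its Taylor polynomial of degree $aL$. Its phase has absolute value at most $\pi$, so the error is at most $2^{-aL}$ when the constant $a$ is large. The total Frobenius error is at most
$$2(D+1)2^{-aL}\sqrt m\,\|U\|_{2,1}.$$
We have $m,k\le2^{O(L)}$ and $\|U\|_{2,1}\le\sqrt{2k}\,\|U\|_{2,p}$. A sufficiently large absolute constant $a$ therefore gives the required accuracy.

Expanding the product gives $(aL+1)^{d+1}=Q^{O(1)}$ terms. Each is a monomial in $c$ times a discrete Fourier transform of size $MP^d$. The input of this transform is formed by adding at most $2k$ weighted rows into the locations $\beta(j)$. One progression thus costs $r(k+MP^d)Q^{O(1)}$ operations.

Depth $d$ costs $r(kR_{d,p}+W^dR_{d,p}^2)Q^{O(1)}$ operations in total. Since $R_{d,p}\le k^{1-1/p}Q^{O(1)}$, the lemma follows. ∎

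*Proof of Theorem 5.2.* Abbreviate $\sigma=\sigma_k(X)$ and $\kappa=k^{1/p-1}$. Let $S$ index the $2k$ largest rows of $X$, or all rows if $2k>n$. Rows outside $S$ have norm at most $\sigma/k$, and their norms sum to at most $\sigma$. Hence
$$\|X-X^S\|_{2,p}\le\kappa\sigma.\tag{D.1}$$

Put $\varepsilon_i=\|X_i-X^S\|_{2,p}$. At step $i$, Algorithm 2 receives the wavefield of $V=X-X_i$. The matrix $X_i-X^S$ has at most $4k$ nonzero rows, so
$$\|V\|_{2,1}\le\sigma+2\varepsilon_i/\kappa .$$
By Lemma D.1, the noise in this input has norm at most $\|N\|_F+n^{-10}(\varepsilon_i+\|X\|_{2,p})$.

Let $I=S\cup\operatorname{supp}X_{i+1}$, so that $|I|\le4k$. The matrix $X_{i+1}$ is a best approximation to $(X_i+Z)^I$ with at most $2k$ nonzero rows. Comparing it with $X^S$ gives
$$\varepsilon_{i+1}\le2\|(X_i+Z)^I-X^S\|_{2,p}\le2\|(Z-V)^I\|_{2,p}+2\kappa\sigma .$$
Theorem 5.1 and $\kappa\le1$ now yield
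$$\varepsilon_{i+1}\le\tfrac12\varepsilon_i+\tfrac{17}8\kappa\big(\sigma+\|N\|_F\big)+\tfrac18n^{-10}\|X\|_{2,p}.$$
Since $\varepsilon_0\le\|X\|_{2,p}$, we obtain
$$\varepsilon_{11L}\le\tfrac{17}4\kappa\big(\sigma+\|N\|_F\big)+\big(2^{-11L}+\tfrac14n^{-10}\big)\|X\|_{2,p}.$$
Adding (D.1) proves (V.3). The sensor count is (V.1), and the operation count follows from Theorem 5.1 and Lemma D.1. ∎

*Proof of Corollary 5.3.* Algorithm 2 maps zero data to zero. For any $V$, apply Theorem 5.1 with $p=2$ and noise $-AV$. This gives
$$\|V^I\|_F\le\frac{\|V\|_{2,1}+\|AV\|_F}{16\sqrt k}\qquad(|I|\le4k).\tag{D.2}$$

Now take $V=\hat X-X$, so that $\|AV\|_F\le2\eta$. Let $S$ index the $k$ largest rows of $X$. The inequality $\|\hat X\|_{2,1}\le\|X\|_{2,1}$ and (D.2) imply
$$\|V\|_{2,1}\le2\|V^S\|_{2,1}+2\sigma_k(X)\le\tfrac18\|V\|_{2,1}+\tfrac14\eta+2\sigma_k(X).$$
Hence $\|V\|_{2,1}\le\frac{16}7\sigma_k(X)+\frac27\eta$.

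Apply (D.2) to the $k$ largest rows of $V$. The other rows have total Frobenius norm at most $\|V\|_{2,1}/\sqrt k$. Therefore
$$\sqrt k\,\|V\|_F\le\tfrac{17}{16}\|V\|_{2,1}+\tfrac18\eta\le3\sigma_k(X)+\eta .$$

Finally, a $4k$-sparse vector satisfies $\|\mathbf v\|_1\le2\sqrt k\,\|\mathbf v\|$. Substituting this into (D.2) gives $\|A\mathbf v\|\ge14\sqrt k\,\|\mathbf v\|$. ∎

## Appendix E: Proof of Corollary 6.1

Put $C_f=\sum_i\|\mathbf c_i\|$, and define $X$ by
$$\mathbf x^j=\sum_i\mathbf c_i\sum_{l\equiv j\ (\mathrm{mod}\ n)}\ell^{-1/2}\exp\big(-\pi(l-n\theta_i)^2/\ell\big).$$
Then $\|X\|_F\le\|X\|_{2,1}\le2C_f$. Keeping only the terms with $|l-n\theta_i|\le\ell$ shows that $\sigma_{k'}(X)\le3e^{-\pi\ell}C_f$.

Poisson summation gives
$$f_X(t)=\sum_{b\in\mathbb Z}g(t+bn)f(t+bn).$$
For $|t|\le n/2$, it follows that
$$\|f_X(t)-g(t)f(t)\|\le3e^{-\pi\ell/4}C_f.\tag{E.1}$$

Multiply the reading at each position $t$ by $g(t)$. The resulting data are $AX+N'$, where $\|N'\|_F\le\|N\|_F+3\sqrt m\,e^{-\pi\ell/4}C_f$. Since $m\le2^{O(L)}$, Theorem 5.2 with $p=2$ and sparsity $k'$ gives
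$$\|X-\hat X\|_F\le\frac{6\|N\|_F}{\sqrt k}+3n^{-10}C_f$$
when $a$ is sufficiently large. Parseval's identity and (E.1) complete the proof. ∎
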